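# Ricci flow near real and complex hyperbolic space without decay, and Einstein metrics with measurable conformal infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every real or complex hyperbolic manifold of real dimension at least 3 is stable under the Ricci flow for perturbations that are merely small in $L^\infty$. No decay is assumed, and the smallness constant depends only on the dimension. The flow exists for all time and becomes asymptotically Einstein. On the universal cover it converges, modulo diffeomorphisms, whenever the initial metric has measurable boundary values. In general it need not converge. This answers two questions of Bamler. We also extend the existence theorems of Graham–Lee and Biquard to bounded measurable data at infinity.

## 1. Introduction

Let $(X,\bar g)$ be real hyperbolic space of curvature $-1$, or complex hyperbolic space of holomorphic curvature $-4$, of real dimension $d\ge3$. Then $\operatorname{Ric}\bar g=-\Lambda\bar g$ with $\Lambda=d-1$ or $d+2$, respectively. On a complete manifold $M$ covered by $X$, consider the normalized Ricci–DeTurck flow
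$$\partial_tg=-2\operatorname{Ric}g-2\Lambda g+\mathcal L_Wg,\qquad W^k=g^{ij}(\Gamma^k_{ij}-\bar\Gamma^k_{ij}).\tag{1}$$
Pulling back by the flow of $-W$ gives the normalized Ricci flow. Norms and covariant derivatives refer to $\bar g$.

### Known results

Stability of $X$, or of Poincaré–Einstein metrics, was proved under decay or integrability assumptions in [LY, SSS, Ba, QSW, Wu, KY]. The weakest such assumption on $X$ is Bamler's [B2]. He allows $g_0-\bar g=h_1+h_2$, where $|h_1|\le\varepsilon/(1+r)$ and $h_2$ is small in $L^\infty\cap L^q$ for some $q<\infty$.

For symmetric spaces of noncompact type without real or complex hyperbolic factors, Bamler needs no decay at all. For the remaining spaces he asks two questions [B2, §1.1].

1. On $X$, does the flow exist for all time for every $L^\infty$-small perturbation, and under what assumptions does it converge to an Einstein metric?
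2. Does his convergence theorem without decay also hold on $\mathbb H^3$?

For real hyperbolic manifolds of finite volume, Bamler [B1] proved stability without decay, extending the compact case [Ye]. His $\varepsilon$ depends on a volume or diameter bound. He notes that a theorem on $X$ without decay would remove this dependence.

Einstein metrics near $\bar g$ with prescribed structure at infinity were constructed by Graham and Lee [GL] in the real case, for $C^{2,\alpha}$ data, and by Biquard [Bi] in the complex case. The lowest regularity I know of is $C^{1,1}$, in the real case, due to Bahuaud and Lee [BL].

### New results

The positive constants $\varepsilon,\delta,C$ below depend only on $d$. A solution of (1) is called *small* if $\sup|g_t-\bar g|\le\delta$.

**Theorem A.** Let $M$ be any complete manifold covered by $X$, and let $g_0$ be a smooth metric with $\|g_0-\bar g\|_\infty\le\varepsilon$. Then (1) has a small solution for all $t\ge0$, and
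$$\|g_t-\bar g\|_\infty\le C\|g_0-\bar g\|_\infty .$$
As $t\to\infty$, both $\operatorname{Ric}g_t+\Lambda g_t$ and $W$ tend to zero uniformly, with all derivatives. If $g_0-\bar g\in L^2$, in particular if $M$ has finite volume, then $g_t\to\bar g$ in $C^\infty_{loc}$ and exponentially in $L^2$.

For the next statements, use horospherical coordinates $(y,s)\in N\times\mathbb R$ on $X$. Here $N$ is $\mathbb R^{d-1}$ or the Heisenberg group, and the ideal boundary minus a point lies at $s=+\infty$. In the standard orthonormal frame (§2.2), a symmetric 2-tensor is a matrix-valued function. We say that $g$ has *boundary value* $g_\partial\in L^\infty(N)$ if, for every compact $K\subset N$,
$$\int_\sigma^{\sigma+1}\!\!\int_K|g(y,s)-g_\partial(y)|\,dy\,ds\to0\qquad(\sigma\to\infty).$$

In the real case, let $V_0$ be the space of trace-free symmetric matrices on $\mathbb R^{d-1}$. In the complex case, let $V_0$ be the space of symmetric matrices on the contact plane that anticommute with $J$. In §3 we define constant matrices $g_\xi$, for small $\xi\in V_0$, which induce the conformal class $[e^\xi]$ on that plane. Small functions $b\in L^\infty(N;V_0)$ thus parametrize all measurable conformal structures, respectively compatible almost CR structures, near the standard one.

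**Theorem B.** Every small ancient solution on $X$ is stationary and Einstein, with $W=0$. It has boundary value $g_{b(y)}$ for some $b\in L^\infty(N;V_0)$, and it is determined by $b$. Every $b$ with $\|b\|_\infty\le\varepsilon$ occurs, and the corresponding smooth Einstein metric $E_b$ satisfies $\|E_b-\bar g\|_\infty\le C\|b\|_\infty$.

**Theorem C.** If $M=X$ in Theorem A and $g_0$ has a boundary value, then $g_t$ converges in $C^\infty_{loc}$ to an Einstein metric that depends only on this boundary value.

Theorem C applies to all continuously conformally compact metrics that are $\varepsilon$-close to $\bar g$. It also gives $g_t\to\bar g$ whenever $g_0-\bar g$ tends to zero at infinity, however slowly.

**Theorem D.**

(a) If $M=\mathbb H^3$ in Theorem A, then $(M,g_t,p_t)\to\mathbb H^3$ in the pointed Cheeger–Gromov sense, for any base points $p_t$.

(b) On every $\mathbb H^d$, $d\ge 3$, there are metrics arbitrarily close to $\bar g$ whose normalized Ricci flow converges at no point.

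So the answer to the second question on $\mathbb H^3$ is yes for Cheeger–Gromov convergence. It is no if, as in the formulation of [B2, Theorem 1.1], the diffeomorphisms must themselves converge to a diffeomorphism.

### Method

We follow the scheme of Bahuaud [Ba]. He writes (1) as a uniformly degenerate linear heat equation plus a remainder that behaves better at the boundary. He then trades tangential derivatives against powers of the defining function $x=e^{-s}$, and obtains stability from an $L^2$ spectral gap.

Without decay, the remainder gains no power of $x$. We replace this gain by a normal form (§3). The non-decaying part of the metric satisfies a one-dimensional heat equation, up to tangential divergences and terms quadratic in a quantity $z$. The spectral gap gives a bound for $\iint|z|^2$ that is uniform in time (§§4–5). Square-function bounds of this kind go back to Koch and Lamm [KL], and were used on cusps in [B1]. Trading tangential derivatives for powers of $x$ then gives a Liouville theorem, which closes a blow-up argument.

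## 2. Preliminaries

### 2.1 Local theory and the spectral gap

For $h=g-\bar g$, equation (1) reads
$$\partial_th=g^{ij}\nabla_i\nabla_jh+2\mathring Rh+Q_0(h)+Q_1(h)(\nabla h,\nabla h),\qquad Q_0=O(|h|^2).$$
Its linearization is $\partial_t+L$, where $L=\nabla^*\nabla-2\mathring R$. In the real case $\mathring Rh=h-(\operatorname{tr}h)\bar g$. In the complex case $\mathring Rh=h-(\operatorname{tr}h)\bar g-3h(J\cdot,J\cdot)$.

We use the following standard facts [Sh, Si, SSS, B1]. They require no injectivity radius bound.

* **(F1)** If $\|h_0\|_\infty$ is sufficiently small, a solution with $\|h_t\|_\infty\le C\|h_0\|_\infty$ exists for a time depending only on $d$. Small solutions satisfy $(\partial_t-g^{ij}\nabla_i\nabla_j)|h|^2\le C|h|^2$, and hence $\|h_t\|_\infty\le e^{Ct}\|h_0\|_\infty$.
* **(F2)** Small solutions satisfy $|\nabla^lh_t|\le C_l\min(t,1)^{-l/2}\sup_{[0,t]}\|h\|_\infty$. For two small ancient solutions, linear Schauder estimates give $|\nabla^l(g-\tilde g)|\le C_l\sup|g-\tilde g|$.

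Koiso's argument [Be, Ch. 12] integrates $|\nabla h|^2\ge\nabla_ih_{jk}\nabla_jh_{ik}$ by parts. It gives
$$\int\langle Lh,h\rangle\ge\int\Lambda|h|^2-\langle\mathring Rh,h\rangle\ge(d-2)\int|h|^2\ge\int|h|^2.\tag{2}$$

**Lemma 1.** Let $k=g-\tilde g$, where $g,\tilde g$ are small solutions and $|\nabla\tilde g|+|\nabla^2\tilde g|\le C\delta$. Alternatively, let $k$ be a bounded solution of $(\partial_t+L)k=0$. For $\rho=e^{-\kappa\operatorname{dist}(p,\cdot)}$ with $\kappa=\kappa(d)$ large,
$$\|\rho k_t\|_{L^2}\le e^{Ct}\|\rho k_0\|_{L^2},\qquad\|k_t\|_{L^2}^2\le e^{-t}\|k_0\|^2_{L^2}.$$

*Proof.* In the first case,
$$(\partial_t+L)k=\nabla_i\big((g^{ij}-\bar g^{ij})\nabla_jk\big)+O(\delta|k|+\delta|\nabla k|+|\nabla k|^2).$$
By (2), $\int\langle Lf,f\rangle\ge\frac34\|f\|^2+c\|\nabla f\|^2$. Testing with $\rho^2k$ therefore gives, in both cases,
$$\tfrac{d}{dt}\|\rho k\|^2\le-\|\rho k\|^2+C\big\||\nabla\rho|\,k\big\|^2 .$$
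This holds for compactly supported Lipschitz $\rho$, and by approximation for $\rho=e^{-\kappa(\operatorname{dist}(p,\cdot)-R)_+}$. Taking $R=0$ gives the first claim. If $k_0\in L^2$, letting $R\to\infty$ shows first that $\|k_t\|_{L^2}\le e^{Ct}\|k_0\|_{L^2}$, and then that the last term tends to zero. ∎

### 2.2 The solvable model

Identify $X$ with its Iwasawa group $S$, and let $o$ be the identity. The Lie algebra $\mathfrak s=\mathbb Re_0\oplus\mathfrak n$ has an orthonormal basis $e_0,\dots,e_{d-1}$ with $[e_0,e_a]=-\alpha_ae_a$. The index $a$ always satisfies $a\ge1$.

* In the real case $\mathfrak n=\mathfrak n_1$ is abelian and all $\alpha_a=1$.
* In the complex case $\mathfrak n=\mathfrak n_1\oplus\mathbb Re_*$ with $e_*=Je_0$. The weights are $1$ on $\mathfrak n_1$ and $2$ on $e_*$, and $[p,q]=-2\langle Jp,q\rangle e_*$ for $p,q\in\mathfrak n_1$.

Put $H=\sum\alpha_a$, so that $H\ge2$ and $H-\alpha_a\ge1$. In the coordinates $(y,s)\mapsto y\exp(se_0)$,
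$$e_0=\partial_s,\qquad e_a=e^{-\alpha_as}Y_a,\qquad d\mathrm{vol}=e^{Hs}dy\,ds,$$
where the $Y_a$ are left-invariant fields on $N$. A prime denotes $\partial_s$.

We have $\nabla_{e_0}e_i=0$. The skew maps $\Omega_a=\nabla_{e_a}$ on $\mathfrak s$ are
$$\Omega_pe_0=p,\quad\Omega_pe_*=Jp,\quad\Omega_pq=-\langle p,q\rangle e_0-\langle Jp,q\rangle e_*,$$
$$\Omega_*e_0=2e_*,\quad\Omega_*e_*=-2e_0,\quad\Omega_*q=Jq.$$
In the real case, omit everything involving $J$ or $e_*$. Regard tensors as functions with values in $V=\operatorname{Sym}^2\mathfrak s^*$. Then
$$L=-\partial_s^2-H\partial_s+\mathcal A,\qquad\mathcal A=-\sum_a(e_a^2+2\Omega_ae_a)+\mathcal C,\qquad\mathcal C=-\sum_a\Omega_a^2-2\mathring R.\tag{3}$$

View $V_0\subset V$ as a space of tensors supported on $\mathfrak n_1$, and let $\Pi$ be the orthogonal projection onto it. The formulas above give
$$\Pi\Omega_p\Pi=0\qquad(p\in\mathfrak n_1).\tag{4}$$

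The next lemma is the familiar indicial computation; compare [GL, Bi].

**Lemma 2.** The symmetric matrix $\mathcal C$ vanishes on $V_0$ and is positive definite on $V_0^\perp$.

*Proof.* For $h\in V_0$, the formulas give $-\sum\Omega_a^2h=2h$ in the real case and $8h$ in the complex case. In both cases this equals $2\mathring Rh$.

Let $V_+$ be the sum of the positive eigenspaces of $\mathcal C$. It contains $\bar g$. It also contains $\mathcal L_\eta\bar g$ for all $\eta\in\mathfrak s$, because $L\mathcal L_\eta\bar g=\mathcal L_{(\nabla^*\nabla+\Lambda)\eta}\bar g$ and $\nabla^*\nabla=-\sum\Omega_a^2\ge0$ on $\mathfrak s$. In the real case these tensors span $V_0^\perp$.

In the complex case, the Hermitian tensors are $\mathcal C$-invariant and $\mathring R<0$ on them, so they lie in $V_+$. On anti-Hermitian tensors, $\mathcal C$ commutes with $h\mapsto h(J\cdot,\cdot)$. Writing $p\odot q=p\otimes q+q\otimes p$, we have
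$$\mathcal L_{e_*}\bar g=-2e_0\odot e_*,\qquad\mathcal L_p\bar g=-e_0\odot p+2e_*\odot Jp.$$
The anti-Hermitian parts of these tensors, together with their images under $h\mapsto h(J\cdot,\cdot)$, span the anti-Hermitian part of $V_0^\perp$. ∎

## 3. A normal form

Let $g$ be an inner product on $\mathfrak s$ near $\bar g$. Let $\gamma=g|_{\mathfrak n}$, and let $\gamma_1$ be the quotient inner product on $\mathfrak n/[\mathfrak n,\mathfrak n]\cong\mathfrak n_1$. Define $\pi(g)=\pi(\gamma)\in V_0$ as follows.

* In the real case, $\pi$ is the trace-free part of $\log\gamma_1$.
* In the complex case, $\pi=\log\big(\gamma_1(-(\gamma_1^{-1}J)^2)^{1/2}\big)$. Equivalently, choose a $\gamma_1$-orthogonal symplectic basis $p_j,q_j$ with $|p_j|_{\gamma_1}=|q_j|_{\gamma_1}$. Then $e^\pi$ is the inner product making this basis orthonormal.

The map $\pi$ is smooth, and $d\pi_{\bar g}=\Pi$. It is invariant under scaling and under $\operatorname{Ad}S$, which acts on $\mathfrak n/[\mathfrak n,\mathfrak n]$ by scalars. Moreover,
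$$d\pi_\gamma(\operatorname{Ric}\gamma)=0,\tag{5}$$
where $\gamma$ is regarded as a left-invariant metric on $N$. In the real case $\gamma$ is flat. In the complex case, lift $p_j,q_j$ to the $\gamma$-orthogonal complement of $e_*$. Then $\operatorname{Ric}\gamma$ is diagonal with equal entries on $p_j$ and $q_j$, so $\pi(\gamma+t\operatorname{Ric}\gamma)$ is constant.

Each $\xi\in V_0$ is a derivation of $\mathfrak s$. Hence the left-invariant metrics
$$\operatorname{Ad}(\exp\eta)^*(e^{\xi/2})^*\bar g,\qquad\eta\in\mathfrak s,$$
are pullbacks of $\bar g$ by automorphisms. The derivative of their DeTurck field in $\eta$ at $(0,0)$ is the invertible map $\nabla^*\nabla+\Lambda$ on $\mathfrak s$. The implicit function theorem gives $\eta(\xi)$ with $W=0$. Call the resulting metric $g_\xi$.

Each $g_\xi$ is a stationary solution of (1), and $\pi(g_\xi)=\xi$. Being a pullback of $\bar g$ by an automorphism, it satisfies
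$$|ds|_{g_\xi}=1,\qquad\operatorname{ad}_\nu|_{\mathfrak n}\text{ is symmetric for }g_\xi,\tag{6}$$
where $\nu$ is the unit normal of $\mathfrak n$.

Define new unknowns
$$u=\pi(g),\qquad v=(1-\Pi)(g-g_{\pi(g)}),\qquad w=u+v.$$
By Lemma 2, the family $g_\xi$ is tangent to $V_0$. So $g\mapsto w$ is a local diffeomorphism whose differential at $\bar g$ is the identity, and $v=0$ exactly on the family $g_\xi$. Put
$$\partial w=(e_0w,\dots,e_{d-1}w),\qquad z=(v,\partial w),\qquad\Box=\partial_t-\partial_s^2-H\partial_s.$$

**Proposition 3.** Equation (1) takes the form
$$(\partial_t+L)w=\sum_{i\ge0}e_if^i+r.\tag{7}$$
Here $f^i$ and $r$ are smooth functions of $(u,z)$ that vanish on $\{z=0\}$ and have zero differential at the origin. In addition, $f^0$ and $\Pi r$ are $O(|z|^2)$. Furthermore,
$$\Box u=\sum_ae_aF^a+\partial_s\Pi f^0+\Pi r,\tag{8}$$
with smooth functions $F^a(u,z)=O(|z|)$.

*Proof.* The principal part of the equation for $w$ is $g^{ij}e_ie_jw$, and constants with $v=0$ are solutions. After commuting $e_0$ past $e_a$, we obtain
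$$(\partial_t+L)w=(g^{00}-1)w''+\sum_{a,j}b^{aj}(w)e_ae_jw+B(u)v+\sum_iB^i(u)e_iw+O(|z|^2).\tag{9}$$
The coefficients $b^{aj},B,B^i$ vanish at $0$, and the last term is a smooth function of $(u,z)$.

*Step 1: $\Pi B=\Pi B^0=0$.* It suffices to consider metrics $g=g(s)$. Let $\ell=|ds|_g$, let $\nu$ be the unit normal of the level sets, and let $D=\operatorname{ad}_\nu|_{\mathfrak n}$. Write $D\cdot T=-T(D\cdot,\cdot)-T(\cdot,D\cdot)$. On $N$-invariant tensors along the level sets,
$$\dot T:=\mathcal L_\nu T=\ell T'+D\cdot T.$$
The level sets are equidistant, so the Gauss and Riccati equations give
$$-2\operatorname{Ric}g|_{\mathfrak n}=-2\operatorname{Ric}\gamma+\ddot\gamma-\dot\gamma\gamma^{-1}\dot\gamma+\tfrac12\operatorname{tr}(\gamma^{-1}\dot\gamma)\dot\gamma.$$

At a given $s$, use a $\gamma$-orthonormal basis, and split $D=D_++D_-$ into symmetric and skew parts. Expanding gives
$$\ddot\gamma-\dot\gamma^2=\ell^2\gamma''+\ell\ell'\gamma'-\ell^2\gamma'^2+\ell D'\cdot\gamma+2\ell[D_-,\gamma']-2[D_-,D_+].$$
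By (6), $\ell-1$ and $D_-$ are $O(|v|)$. The $\operatorname{Ad}S$-invariance of $\pi$ gives $d\pi(D\cdot\gamma)=d\pi(D'\cdot\gamma)=0$.

In the real case $D_-=0$. In the complex case, $D$ is block triangular for $e_*^\perp\oplus\mathbb Re_*$, with scalar diagonal blocks. So the $e_*^\perp$ block of $[D_-,D_+]$ is $O(|D_-|^2)$, and $d\pi$ sees only this block.

Next, $\frac12\operatorname{tr}\dot\gamma=H+O(|z|)$ and $d\pi(\dot\gamma)=\ell u'$. Finally, $d\pi(\gamma)=0$, and $d\pi(\mathcal L_Wg)=ds(W)u'=O(|z|^2)$ because $W=O(|z|)$. Together with (5), these give
$$\partial_tu=g^{00}u''+Hu'+O(|z|^2).$$
Comparing with (9) proves Step 1.

*Step 2: $\Pi B^a\Pi=0$ for $e_a\in\mathfrak n_1$.* Consider the isometric automorphism equal to $-1$ on $\mathfrak n_1$ and $+1$ on its orthogonal complement. All our constructions are equivariant under it. It fixes $u$ and $\partial_tu$ and reverses $e_au$, which proves the claim.

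*Step 3.* Take $f^0=(g^{00}-1)w'$, which is $O(|z|^2)$ by (6). Modulo smooth $O(|z|^2)$ terms, we have
$$(g^{00}-1)w''\equiv e_0f^0,\qquad b^{aj}e_ae_jw\equiv e_a(b^{aj}e_jw),$$
and, by Step 2,
$$\Pi B^ae_aw\equiv e_a(\Pi B^av)\qquad(e_a\in\mathfrak n_1).$$
Since $e_*=-\frac12[p,Jp]$ for a unit vector $p\in\mathfrak n_1$, the term $B^*e_*w$ is of the type $b^{aj}e_ae_jw$. By Step 1, all remaining terms linear in $z$ take values in $V_0^\perp$. Put them into $r$. This proves (7).

For (8), apply $\Pi$ to (7) and use (3), (4) and the same commutator identity for $e_*$. ∎

## 4. Two linear results

Let $\mathcal G$ be the identity component of the isometry group of $X$. Put
$$\Gamma_\tau(s)=(4\pi\tau)^{-1/2}e^{-(s-H\tau)^2/4\tau}.$$
The solution operator of $\Box$ is $f\mapsto\int\Gamma_\tau(s-\cdot)f(s)\,ds$, and
$$\int\Gamma_\tau(s-s_0)e^{-\beta s}ds=e^{-\beta s_0-\beta(H-\beta)\tau}.\tag{10}$$
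For $\varphi\in C_c^\infty(N)$, write $\|Y\varphi\|_1=\sum_a\|Y_a\varphi\|_{L^1}$.

### 4.1 A Liouville theorem

**Proposition 4.** Let $k$ be a bounded solution of $(\partial_t+L)k=0$ on $X\times(-\infty,0]$. Suppose that
$$\Big|\int_N\varphi\,\Pi(\phi^*k)(y,s,t)\,dy\Big|\le Ce^{-s}\|Y\varphi\|_1$$
for all $\phi\in\mathcal G$, $\varphi\in C_c^\infty(N)$, $s\ge0$ and $t\le0$. Then $k=0$.

*Proof.* All derivatives of $k$ are bounded. Put $U(s,t)=\int\varphi\,\phi^*k\,dy$. We claim that for each $\beta\in[0,H)$ there are $l$ and $C$, independent of $\phi,\varphi,s,t$, such that
$$|U(s,t)|\le Ce^{-\beta s}\|\varphi\|_{W^{l,1}}.\tag{11}$$
The Sobolev norm is defined using the $Y_a$.

The case $\beta=0$ is clear. Suppose (11) holds for $\beta$, and let $0<\beta'\le\beta+1$ with $\beta'<H$. By (3),
$$(\Box+\mathcal C)U=\sum_a\int\varphi\,(e_a^2+2\Omega_ae_a)\phi^*k\,dy.$$
The right side is bounded by $C\|\varphi\|_{L^1}$. For $s\ge0$, moving the tangential derivatives onto $\varphi$ gains a factor $e^{-s}$ over (11). So the right side is at most $Ce^{-\beta's}\|\varphi\|_{W^{l+2,1}}$ for all $s$.

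Apply Duhamel's formula from time $t_0$ and let $t_0\to-\infty$. The $V_0$ part of the initial term tends to zero by the hypothesis and (10). The other part tends to zero by Lemma 2. The source term is integrable in time by (10). This gives (11) for $\beta'$, and the claim follows by induction.

Now let $\chi\in C_c^\infty(\mathcal G)$ and $k_\chi=\int\chi(\phi)\,\phi^*k\,d\phi$. This is again a bounded solution. A point at distance $s$ from $o$ has the form $\phi_0\exp(se_0)$, with $\phi_0$ in the compact stabilizer of $o$. At this point,
$$|k_\chi|=\Big|\int\chi(\phi\phi_0^{-1})\,(\phi^*k)(\exp se_0)\,d\phi\Big|.$$
Use the Iwasawa decomposition to write $\phi=\phi_1y$ with $y\in N$, and integrate first over $y$. The inner integrals have the form $U$, with uniformly bounded test functions, and $\phi_1$ ranges over a compact set. Hence (11) gives
$$|k_\chi|\le C_\chi e^{-\frac34H\operatorname{dist}(o,\cdot)}.$$
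Since balls have volume $O(e^{Hr})$, we get $\sup_t\|k_\chi(t)\|_{L^2}<\infty$. Lemma 1 forces $k_\chi=0$. As $\chi$ is arbitrary, $k=0$. ∎

### 4.2 A coercive energy

From now on, unmarked $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(N,dy;V)$ at fixed $s$. Put $\Delta_1=\sum_{e_a\in\mathfrak n_1}Y_a^2$.

**Lemma 5.** There are mutually orthogonal projections $P_j$, $j\in\mathbb Z$, with $\sum P_j=1$, which commute with every $\mathcal A(s)$ and with $\Pi$, $\Delta_1$ and $Y_*$. On the range of $P_j$,
$$ce^{2j}\le-\Delta_1\le Ce^{2j},\qquad|Y_*|\le Ce^{2j}.$$

*Proof.* We take $P_j=1_{[e^{2j},e^{2j+2})}(\mathcal T)$ for a suitable positive operator $\mathcal T$. In the real case, $\mathcal T=-\Delta_1$.

In the complex case, let $\mathcal J$ be the skew derivation of $\mathfrak s$ equal to $J$ on $\mathfrak n_1$ and $0$ on $e_0,e_*$, acting on $V$. It commutes with $\mathcal C,\Pi,\Omega_*$, and
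$$[\mathcal J,\Omega_p]=\Omega_{Jp},\qquad[\Delta_1,Y_p]=4Y_{Jp}Y_*.$$
Thus $\Delta_1+4Y_*\mathcal J$ commutes with $\sum_{e_a\in\mathfrak n_1}\Omega_aY_a$, and hence with $\mathcal A(s)$. Put
$$\mathcal T=-\Delta_1-4Y_*\mathcal J+4\|\mathcal J\|_{op}|Y_*|.$$

After Fourier transform in the centre, $Y_*=i\lambda$, and $-\Delta_1$ is the Landau Hamiltonian with eigenvalues $2|\lambda|(2n+d/2-1)$, $n\ge0$. Therefore $|Y_*|\le-\Delta_1\le\mathcal T\le-C\Delta_1$.

For fixed $\lambda\ne0$, the operator $\mathcal T$ has pure point spectrum, and each eigenspace lies in finitely many Landau levels. Each $Y_p$ maps a level boundedly into the adjacent levels. So the formal commutation implies that $\mathcal A(s)$ preserves the eigenspaces of $\mathcal T$. ∎

Define
$$E_0(k)=\sum_a\|e_ak\|^2+\|(1-\Pi)k\|^2,\qquad E(k)=\|k'\|^2+E_0(k).$$
By Lemma 5, $E(k)=\sum_jE(P_jk)$. For positive functions $G(s)$ and $m(s)$, set
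$$Q_m(k)=\int G\Big[m\big(\|k'\|^2+\langle\mathcal Ak,k\rangle\big)+\Big(\frac{Hm'-m''}2-\frac{G'}Gm'\Big)\|k\|^2\Big]ds.$$

**Proposition 6.** There are $\theta\in(0,1)$, $c>0$ and a smooth function $m:\mathbb R\to(0,1]$ with
$$1-m+|m'|+|m''|\le C\min(1,e^{-2s})$$
such that the following holds. Let $G>0$ be integrable with $|G'|\le\theta G$. Let $k(s)\in\operatorname{ran}P_j$ vanish for $s\ll0$, with $\|k\|$ and $\|k'\|$ bounded. Then
$$Q_{m(\cdot-j)}(k)\ge c\int G\,E(k)\,ds.$$

*Proof.* Put $x=e^{j-s}$, so that $E_0(k)\ge cx^2\|k\|^2$. We have
$$\langle\mathcal Ak,k\rangle=\sum\|e_ak\|^2+2\sum\langle e_ak,\Omega_ak\rangle+\langle\mathcal Ck,k\rangle.$$
For $x\le1$, (4) and Lemma 5 bound the middle term by $Cx\|k\|\|(1-\Pi)k\|+Cx^2\|k\|^2$. For $x\ge1$, bound it by $\frac12\sum\|e_ak\|^2+C\|k\|^2$. With Lemma 2, we obtain constants $c_0\le1$, $C_0$ and $x_0$ such that
$$\langle\mathcal Ak,k\rangle\ge c_0E_0(k)-C_0x^21_{\{x\le x_0\}}\|k\|^2.\tag{12}$$

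For large $R$, put
$$\mu=(1+R^2x^2)^{-H/2},\qquad\sigma=\frac{R^2x^2}{1+R^2x^2}.$$
Then $\mu'=H\sigma\mu$ and $\sigma'=-2\sigma(1-\sigma)$. Consequently $Q_\mu(k)\ge q(k)-\theta H\int G\mu\sigma\|k\|^2$, where
$$q(k)=\int G\mu\Big[\|k'\|^2+\langle\mathcal Ak,k\rangle+\tfrac{H(H+2)}2\sigma(1-\sigma)\|k\|^2\Big]ds.$$

Choose $x_1$ with $C_0x_1^2\le\frac18$. Then choose $x_2\in(0,x_1)$ and functions $\chi_1,\chi_2$ of $s-j$ with $\chi_1^2+\chi_2^2=1$ and $\chi_1'^2+\chi_2'^2\le\frac18$, supported in $\{x\le x_1\}$ and $\{x\ge x_2\}$ respectively.

*Suppose $k$ is supported in $\{x\le x_1\}$.* If $R^2\ge8C_0$, then $C_0x^2\le\sigma/4$ there. Expanding $\int G\mu\|k'+\sigma k\|^2\ge0$ gives
$$\int G\mu\|k'\|^2\ge\int G\mu\sigma\big[(H-1)\sigma-2(1-\sigma)-\theta\big]\|k\|^2.$$
Since $H\ge2$, this and (12) yield $q(k)\ge(\frac34-\theta)\int G\mu\sigma\|k\|^2$.

*Suppose $k$ is supported in $\{x\ge x_2\}$.* Write $G\mu=e^{Hs}\omega^2$. On this region,
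$$|\omega'/\omega|\le\tfrac12(\theta+H(1-\sigma))\le\eta,$$
where $\eta$ is as small as we like if $R$ is large and $\theta$ is small. Apply the spectral gap (2) to $\omega k$, and use $\mathcal A\ge-C$. This gives
$$\int G\mu\|k\|^2\le(1+\eta)\,q(k)+C\eta\int G\mu\|k\|^2.$$

In both cases, therefore, $q(k)\ge\frac12\int G\mu\sigma\|k\|^2$. We may also assume $\sigma\ge\frac12$ on $\{x\ge x_2\}$. For general $k$, the localization identity gives
$$q(k)=q(\chi_1k)+q(\chi_2k)-\int G\mu(\chi_1'^2+\chi_2'^2)\|k\|^2\ge\tfrac14\int G\mu\sigma\|k\|^2.$$
Thus $Q_\mu(k)\ge\frac18\int G\mu\sigma\|k\|^2$ for small $\theta$.

Finally, choose $C_1$ with $C_0x^21_{\{x\le x_0\}}\le C_1\mu\sigma/8$. By (12), $Q_1(k)+C_1Q_\mu(k)\ge c_0\int GE(k)$. Take $m(s-j)=(1+C_1\mu)/(1+C_1)$. ∎

Define $\mathfrak m(s)=\sum_jm(s-j)P_j$. Then $0\le\mathfrak m\le1$, and $\mathfrak m(s)\to1$ strongly as $s\to\infty$. The bounds on $m$ give
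$$\|\mathfrak mk-\Pi k\|^2+E(\mathfrak mk)\le CE(k).\tag{13}$$

## 5. Estimates uniform in time

Let $G_0$ be the probability density proportional to $1/\cosh(\theta s)$, and put $G_\tau=G_0*\Gamma_\tau$. Then $\partial_\tau G_\tau=G_\tau''-HG_\tau'$ and $|G_\tau'|\le\theta G_\tau$. We also have
$$\int G_\tau\min(1,e^{-s})\,ds\le Ce^{-c\tau},\qquad\Gamma_\tau+|\Gamma_\tau'|\le CG_\tau\quad(\tau\ge1).\tag{14}$$
The first bound follows from (10) with $\beta=\theta/2$. For the second, put $p=|s-H\tau|/2\tau$. Then $|\Gamma_\tau'|=p\Gamma_\tau$, while
$$G_\tau(s)\ge c\int_{-1}^1\Gamma_\tau(s-s')\,ds'\ge c\,\Gamma_\tau(s)\frac{\sinh p}p.$$

In this section, $w$ and $\tilde w$ are solutions on $X\times[t_0,T]$ with all derivatives bounded. We assume $|w|+|\partial w|\le\varrho$ and $|\tilde w|+|\partial\tilde w|\le\varrho$, where $\varrho$ is below a dimensional constant. Put
$$D=\sup(|w-\tilde w|+|\partial w-\partial\tilde w|),\qquad\zeta=z-\tilde z,\qquad Z=|z|+|\tilde z|.$$
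Write $[f]=f(u,z)-f(\tilde u,\tilde z)$. Proposition 3 gives
$$|[f^i]|+|[r]|\le C(\varrho|\zeta|+DZ),\qquad|[f^0]|+|\Pi[r]|\le C(Z|\zeta|+DZ^2).\tag{15}$$

Fix a cutoff $\chi(s)$ equal to $0$ for $s\le-1$ and $1$ for $s\ge0$. For $\varphi\in C_c^\infty(N)$, let $\psi=\varphi(y)\chi(s)$. Constants without a subscript do not depend on $\varphi$. No constant depends on $T-t_0$.

**Proposition 7.** With $G=G_{T-t}$,
$$\frac d{dt}\int G\langle\mathfrak m\psi w,\psi w\rangle\,ds+c\int G\|\psi z\|^2ds\le C_\varphi\varrho^2e^{-c(T-t)}.\tag{16}$$
Moreover,
$$\int_{t_0}^T\!\!\int G\|\psi z\|^2\,ds\,dt\le C_\varphi\varrho^2,\qquad\int_{t_0}^T\!\!\int G\|\psi\zeta\|^2\,ds\,dt\le C_\varphi D^2.\tag{17}$$

*Proof.* Let $k=\psi(w-\tilde w)$. All frame derivatives of $\psi$ of positive order are $O(e^{-s})$. Therefore
$$(\partial_t+L)k=\sum_ie_i(\psi[f^i])+\psi[r]+\mathrm{err},$$
where $|\mathrm{err}|\le C_\varphi De^{-s}$ and the error is supported in $\operatorname{supp}\varphi\times[-1,\infty)$. Similarly,
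$$\|\psi\zeta\|^2\le2E(k)+C_\varphi D^2\min(1,e^{-s}).$$

Let $\mathcal E=\frac12\int G\langle\mathfrak mk,k\rangle\,ds$. Integrating by parts and using the equation for $G$,
$$\frac{d\mathcal E}{dt}=-\sum_jQ_{m(\cdot-j)}(P_jk)+\int G\langle(\partial_t+L)k,\mathfrak mk\rangle\,ds.$$
By Proposition 6, the first term is at most $-c\int GE(k)$.

In the second term, integrate $e_i$ by parts. When it falls on $\mathfrak mk$, use (13) and the first bound in (15). What remains is the error term and the pairing of $\mathfrak mk$ with $\psi[r]-(G'/G)\psi[f^0]$. In that pairing, split
$$\mathfrak mk=(\mathfrak mk-\Pi k)+\Pi k.$$
For the first piece, use (13) again. For the second, use $|\Pi k|\le D|\psi|$ and the second bound in (15).

Altogether, the second term is bounded by the integral against $G$ of
$$C\big(\varrho\|\psi\zeta\|+D\|\psi Z\|\big)E(k)^{1/2}+CD\|\psi Z\|\|\psi\zeta\|+CD^2\|\psi Z\|^2+C_\varphi D^2\min(1,e^{-s}).$$
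For small $\varrho$, Young's inequality and (14) give
$$\frac{d\mathcal E}{dt}+c\int G\|\psi\zeta\|^2\le CD^2\int G\|\psi Z\|^2+C_\varphi D^2e^{-c(T-t)}.\tag{18}$$

First take $\tilde w=0$. Then $Z=|\zeta|$ and $D\le\varrho$, so the first term on the right can be absorbed. This proves (16). Since $0\le\mathcal E\le C_\varphi D^2$, the first bound in (17) follows. For general $\tilde w$, insert this bound for $w$ and $\tilde w$ into (18) and integrate. ∎

For $s_0\ge0$ and $0\le\tau\le T-t_0$, define
$$I(\tau)=\iint\Gamma_\tau(s-s_0)\,\varphi(y)\,u(y,s,T-\tau)\,dy\,ds,\qquad I(0)=\int\varphi\,u(y,s_0,T)\,dy.$$
Then $dI/d\tau=-\iint\Gamma_\tau\varphi\,\Box u$. Insert (8), integrate by parts, and use (10) with $\beta=\alpha_a$. This gives
$$\Big|\frac{dI}{d\tau}\Big|\le C\varrho\,e^{-s_0-\tau}\|Y\varphi\|_1+C\iint(\Gamma_\tau+|\Gamma'_\tau|)(s-s_0)\,|\varphi|\,|z|^2\,dy\,ds.\tag{19}$$
The same bound holds for $I-\tilde I$, with $\varrho$ replaced by $D$ and $|z|^2$ replaced by $Z|\zeta|+DZ^2$.

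We now integrate in $\tau$. For $\tau\le1$, use $\int|\Gamma_\tau'|\le C\tau^{-1/2}$. For $\tau\ge1$, use (14), Cauchy–Schwarz, and (17) with a test function whose square dominates $|\varphi|$. The region $s<0$ is controlled by the first bound in (14). We conclude that
$$\int_0^{T-t_0}\Big|\frac d{d\tau}(I-\tilde I)\Big|\,d\tau\le CDe^{-s_0}\|Y\varphi\|_1+C_{\varphi,s_0}\,\varrho D.\tag{20}$$

## 6. Stability and ancient solutions

**Lemma 8.** There is no sequence of pairs of solutions $g^n,\tilde g^n$ on $X$, defined on time intervals exhausting $(-\infty,0]$, together with numbers $\varrho_n\to0$ and $D_n>0$, such that the following hold.

1. For every $l\ge0$, $|\nabla^l(g^n-\bar g)|+|\nabla^l(\tilde g^n-\bar g)|\le C_l\varrho_n$ and $|\nabla^l(g^n-\tilde g^n)|\le C_lD_n$.
2. $|g^n-\tilde g^n|(o,0)\ge D_n/2$.
3. For all fixed $\phi\in\mathcal G$, $\varphi$, $s_0\ge0$ and $T\le0$, the functions $I_n,\tilde I_n$ formed from $\phi^*g^n,\phi^*\tilde g^n$ satisfy $\inf_\tau|I_n-\tilde I_n|=o(D_n)$.

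*Proof.* A subsequence of $(g^n-\tilde g^n)/D_n$ converges in $C^\infty_{loc}$ to a bounded ancient solution $k\ne0$ of the linearized equation. For the pulled-back solutions, $(u^n-\tilde u^n)/D_n\to\Pi\phi^*k$. By (20) and condition 3,
$$\limsup_n|I_n(0)-\tilde I_n(0)|/D_n\le Ce^{-s_0}\|Y\varphi\|_1.$$
Proposition 4 gives $k=0$, a contradiction. ∎

**Long-time existence.** We claim that, for $\delta$ small and $C$ large, every small solution on $X\times[0,T]$ satisfies $\sup|h|\le C\|h_0\|_\infty$.

Otherwise there are solutions with $D_n=\sup|h^n|\to0$ and $\|h^n_0\|_\infty=o(D_n)$. Choose $(p_n,t_n)$ with $|h^n|(p_n,t_n)\ge D_n/2$. By (F1), $t_n\to\infty$ and $\|h_1^n\|_\infty=o(D_n)$. Restrict to the interval $[1,t_n]$, move $(p_n,t_n)$ to $(o,0)$, and take $\tilde g^n=\bar g$. Condition 1 of Lemma 8 follows from (F2). Condition 3 follows by evaluating $I_n$ at the original time $1$. This contradiction proves the claim.

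By lifting, the claim holds on every quotient $M$. If $\varepsilon$ is small enough, the claim and (F1) extend any small solution by a fixed time while keeping it small. This proves the existence statement and the estimate in Theorem A.

**The trace of an ancient solution.** Let $g$ be a small solution on $X\times(-\infty,0]$. By (20) with $\tilde w=0$, the limit $I(\infty)$ exists. It does not depend on $(s_0,T)$, because
$$\|\Gamma_{\tau+c}(\cdot-s_0)-\Gamma_\tau\|_{L^1}\to0\qquad(\tau\to\infty)$$
for fixed $c$ and $s_0$. It is linear in $\varphi$ and bounded by $C\delta\|\varphi\|_{L^1}$. Hence
$$I(\infty)=\int\varphi\,b[g]\,dy$$
for a unique $b[g]\in L^\infty(N;V_0)$, which we call the *trace* of $g$. Time translates of $g$ have the same trace.

**Lemma 9.** If $\delta$ is small enough, two small ancient solutions with $b[\phi^*g]=b[\phi^*\tilde g]$ for all $\phi\in\mathcal G$ are equal.

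*Proof.* Otherwise take counterexamples with $\delta\to0$, and put $D_n=\sup|g^n-\tilde g^n|$. After an isometry and a time shift, condition 2 of Lemma 8 holds. Condition 1 follows from (F2), and the infimum in condition 3 is zero. ∎

Apply Lemma 9 to $g$ and its time translates. It shows that every small ancient solution is stationary, so $2(\operatorname{Ric}g+\Lambda g)=\mathcal L_Wg$.

As in [GL], the Bianchi identity now gives $\Delta_gW+\operatorname{Ric}_g(W)=0$. By (F2), $\operatorname{Ric}g\le-\frac\Lambda2g$, so $\Delta_g|W|_g^2\ge\Lambda|W|_g^2$. Since $W$ is bounded, the Omori–Yau maximum principle gives $W=0$. Thus $g$ is Einstein.

**End of the proof of Theorem A.** Given $(p_n,t_n)$ with $t_n\to\infty$, lift the flow to $X$ and move $(p_n,t_n)$ to $(o,0)$. A subsequence converges in $C^\infty_{loc}$ to a small ancient solution, which is Einstein with $W=0$. This proves that $\operatorname{Ric}g_t+\Lambda g_t$ and $W$ tend to zero uniformly, with all derivatives. The $L^2$ statement follows from Lemma 1 and (F2). ∎

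## 7. Boundary values of the Einstein metrics

Let $\lambda_\sigma$ be the dilation of $N$ that multiplies $Y_a$ by $e^{-\alpha_a\sigma}$. Fix a smooth compactly supported probability density $\vartheta$ on $N$, and put
$$A_\sigma f(y)=\int\vartheta(y')f(y\cdot\lambda_\sigma y')\,dy'.$$
For each compact $K$ there is a compact $K'$ such that, for $\sigma\ge0$,
$$\|A_\sigma f-f\|_{L^1(K)}\le C\sum_ae^{-\alpha_a\sigma}\|Y_af\|_{L^1(K')},\qquad\|A_\sigma Y_af\|_{L^1(K)}\le Ce^{\alpha_a\sigma}\|f\|_{L^1(K')}.\tag{21}$$

**Lemma 10.** If $g$ is a small stationary solution with trace $b$, then $w(\cdot,s)\to b$ in $L^1_{loc}(N)$ as $s\to\infty$. In particular, $g$ has boundary value $g_{b(y)}$.

*Proof.* We have $\int_1^\infty\Gamma_\tau(s)\,d\tau\to1/H$ as $s\to\infty$. So (14) and (17) give $\int_0^\infty\|z(s)\|^2_{L^2(K')}\,ds<\infty$. Since $z'$ is bounded, $\|z(s)\|_{L^2(K')}\to0$.

Integrating (8) from $\sigma$ to $s$ gives
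$$-H\big(u(s)-u(\sigma)\big)=\big(u'+\Pi f^0\big)\Big|_\sigma^s+\int_\sigma^s\Big(\sum_ae_aF^a+\Pi r\Big)ds'.$$
Apply $A_\sigma$ and use both bounds in (21). For all $s\ge\sigma$,
$$\|A_\sigma u(s)-u(\sigma)\|_{L^1(K)}\le C\sup_{s'\ge\sigma}\|z(s')\|_{L^1(K')}+C\int_\sigma^\infty\|z\|^2_{L^2(K')}\,ds'=:\eta(\sigma),$$
and $\eta(\sigma)\to0$.

Average in $s$ against $\Gamma_\tau$ and let $\tau\to\infty$. By the definition of the trace, $\|A_\sigma b-u(\sigma)\|_{L^1(K)}\le\eta(\sigma)$. Since $A_\sigma b\to b$ and $v(\sigma)\to0$ in $L^1_{loc}$, the lemma follows. ∎

**Uniqueness in Theorem B.** Suppose $b[g]=b[\tilde g]$. By Lemma 10, $|g-\tilde g|(\cdot,s)\to0$ in $L^1_{loc}$.

Let $\phi\in\mathcal G$. It extends to a homeomorphism of the compactification $X\cup N\cup\{\infty\}$. Let $K\subset N$ be compact with $\infty\notin\phi(K)$. For $y$ in a compact set and $s\ge0$, we have $\operatorname{dist}(o,(y,s))=s+O(1)$. So there are a compact set $K'$ and a constant $c_1$ such that, for large $\sigma$,
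$$\phi(K\times[\sigma,\sigma+1])\subset K'\times[\sigma-c_1,\sigma+c_1].$$
Since $\phi$ preserves $e^{Hs}dy\,ds$, it follows that
$$\int_\sigma^{\sigma+1}\!\!\int_K|\phi^*g-\phi^*\tilde g|\,dy\,ds\to0.$$
By Lemma 10, $b[\phi^*g]=b[\phi^*\tilde g]$ almost everywhere. Lemma 9 gives $g=\tilde g$. ∎

## 8. Convergence

**Proof of Theorem C.**

*Step 1: the boundary value evolves by an ODE.* Let $g_\partial(y,t)$ be the left-invariant solution of (1) with initial value $g_\partial(y)$. For left-invariant solutions, Proposition 3 gives
$$\dot v=-\mathcal Cv+O(|w||v|),\qquad\dot u=O(|v|^2).$$
So the corresponding $w_\partial=u_\partial+v_\partial$ stays $O(\varepsilon)$. Uniformly in $y$, we have $v_\partial\to0$ and $u_\partial\to b_\infty$ for some $b_\infty\in L^\infty(N;V_0)$.

Fix $t\ge1$. Apply the weighted estimate of Lemma 1 to $g$ and the left-invariant solution $g_\partial(y,\cdot)$, with centre $(y,s)$. Together with the gradient bound (F2), it gives
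$$|g_t(y,s)-g_\partial(y,t)|^{d+2}\le C_t\int_Xe^{-2\kappa\operatorname{dist}(o,(y',s'))}\,\big|g_0(y\cdot\lambda_sy',s+s')-g_\partial(y)\big|^2\,d\mathrm{vol}(y',s').$$
Integrate over $y$ in a compact set and let $s\to\infty$. The contribution of $(y',s')$ outside a large compact set is uniformly small. The rest tends to zero, by the hypothesis on $g_0$ and the continuity of translations in $L^2_{loc}$. Thus $w(\cdot,s,t)\to w_\partial(\cdot,t)$ in $L^2_{loc}(N)$.

*Step 2: every limit has trace $b_\infty$.* Let $T_n\to\infty$. Along a subsequence, $g_{T_n+t}$ converges in $C^\infty_{loc}$ to a small ancient solution. This solution is stationary; let $b$ be its trace.

Fix $t_0\ge1$ and $\varphi\in C_c^\infty(N)$. Write $w_0=u_0+v_0$ for $w_\partial(\cdot,t_0)$, and put
$$\mathfrak e=\limsup_{\tau\to\infty}\ \limsup_{n\to\infty}\int_{t_0}^{T_n-\tau}\!\!\int G_{T_n-t}\|\psi z\|^2\,ds\,dt.$$

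Integrate (16) over $[t_0,T_n-\tau]$, and let first $n$ and then $\tau$ tend to infinity. The right side contributes $O(e^{-c\tau})$. At the lower endpoint, Step 1 and $\mathfrak m\le1$ bound the limiting energy by $\int\varphi^2|w_0|^2$. At the upper endpoint, Lemma 10 and the strong convergence $\mathfrak m\to1$ show that the energy tends to $\int\varphi^2|b|^2$. Hence
$$c\,\mathfrak e\le\int\varphi^2\big(|w_0|^2-|b|^2\big)\le\int\varphi^2\big(|v_0|^2+C\delta|u_0-b|\big).\tag{22}$$

Next, use (19) with $s_0=0$, $T=T_n$ and the test function $\varphi^2\varphi_1$, where $\varphi_1$ is smooth and $|\varphi_1|\le1$. Integrate it from $\tau$ to $T_n-t_0$ and take the same limits. The first term of (19) and the region $s<0$ contribute nothing in the limit. By (14),
$$\Big|\int\varphi^2\varphi_1(u_0-b)\Big|\le C\mathfrak e,$$
with $C$ independent of $\varphi$ and $\varphi_1$. Taking the supremum over $\varphi_1$ in each component gives $\int\varphi^2|u_0-b|\le C\mathfrak e$.

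Combine this with (22) and absorb the term containing $\delta$:
$$\int\varphi^2|u_0-b|\le C\int\varphi^2|v_0|^2.$$
Letting $t_0\to\infty$ gives $b=b_\infty$. By §7, all subsequential limits coincide. So $g_t$ converges to the unique small stationary solution with trace $b_\infty$. ∎

**Existence in Theorem B.** Given a small $b\in L^\infty(N;V_0)$, take the initial metric whose matrix at $(y,s)$ is $g_{A_sb(y)}$. It is smooth, lies within $C\|b\|_\infty$ of $\bar g$, and has boundary value $g_{b(y)}$. This boundary value is stationary for the ODE, so $b_\infty=b$. After decreasing $\varepsilon$, Theorems A and C produce $E_b$ with the stated bound. This completes the proof of Theorem B. ∎

## 9. Proof of Theorem D

(a) Move $p_t$ to $o$ by isometries of $\bar g$. By Theorem A and (F2), every sequence of times tending to infinity has a subsequence along which the metrics converge to a complete Einstein metric on the same simply connected manifold. In dimension 3 the limit has constant curvature $-1$, so it is isometric to $\mathbb H^3$.

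(b) Let $s_k=k!$ for $k\ge2$. Choose $\eta_0(s)$ with $|\eta_0|\le\varepsilon'$ and all derivatives $O(\varepsilon')$, such that $\eta_0=(-1)^k\varepsilon'$ on $[s_k+1,s_{k+1}]$. Take the initial metric
$$ds^2+e^{2s}\big(e^{2\eta_0}dy_1^2+e^{-2\eta_0}dy_2^2+dy_3^2+\dots+dy_{d-1}^2\big).$$
The solution of (1) with bounded derivatives is unique, so it inherits the translation and reflection symmetries. It is therefore diagonal, with coefficients depending only on $(s,t)$.

Put $\eta=\frac14\log(g_{11}/g_{22})$. The Gauss–Riccati formula in §3 gives
$$\partial_t\eta=\Delta_g\eta+W\eta=g^{00}\eta''+\Big(\sum_ag^{aa}\Big)\eta'.$$
By Theorem A, the two coefficients are within $C\varepsilon'$ of $1$ and $H\ge2$. So $e^{-s-t/2}$ and $e^{s+(H+2)t}$ are supersolutions, and the maximum principle gives
$$|\eta-(-1)^k\varepsilon'|\le2\varepsilon'\big(e^{s_k+1-s-t/2}+e^{s-s_{k+1}+(H+2)t}\big).$$
At the times $t_k=\sqrt k\,s_k$, the right side tends to zero uniformly for $|s|\le t_k/4$.

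The normalized Ricci flow is $\hat g_t=\Psi_t^*g_t$, where $\Psi_t(y,s)=(y,\sigma_t(s))$ and $|\sigma_t(s)-s|\le C\varepsilon'(1+t)$. At any fixed point, therefore,
$$\frac{\hat g_{t_k}(\partial_{y_1},\partial_{y_1})}{\hat g_{t_k}(\partial_{y_2},\partial_{y_2})}=\exp\big(4(-1)^k\varepsilon'+o(1)\big).$$
So $\hat g_t$ converges at no point. ∎
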